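# The law of large numbers and the directional zero–one law for random walks in i.i.d. environments, without ellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every random walk in an i.i.d. random environment on $\mathbb Z^d$ with bounded jumps has a deterministic velocity and satisfies the directional zero–one law. No ellipticity or irreducibility is assumed, and the dimension is arbitrary. We also prove that transience in a single direction, with positive probability, forces a deterministic asymptotic direction. The law of large numbers extends to unbounded jumps dominated by an integrable random variable.

## 1. Introduction

Fix $d\ge1$. An *environment* is a family $\omega=(\omega_x)_{x\in\mathbb Z^d}$ of probability measures on $\mathbb Z^d$. Throughout, the $\omega_x$ are i.i.d., with joint law $\mathbb Q$. Under the quenched law $P^\omega_x$, the walk $X$ is the Markov chain that starts at $x$ and steps from $y$ to $y+z$ with probability $\omega_y(z)$. We write $\mathbb P_x$ for the joint (annealed) law of $(\omega,X)$, and $\mathbb P=\mathbb P_0$. For $\ell\in\mathbb R^d\setminus\{0\}$ let
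$$A_\ell=\{\ell\cdot X_t\to+\infty\}.$$

The jumps are *dominated* if there is an integrable random variable $J\ge0$ such that, almost surely,
$$\omega_0(\{z:|z|>r\})\le \operatorname{Prob}(J>r)\qquad\text{for all }r\ge0.$$
They are *bounded* if $J$ can be taken constant.

**Theorem 1 (law of large numbers).** *For every i.i.d. environment with dominated jumps there is a deterministic $v\in\mathbb R^d$ such that $X_t/t\to v$, $\mathbb P$-almost surely.*

**Theorem 2 (zero–one law and asymptotic direction).** *For every i.i.d. environment with bounded jumps, $\mathbb P(A_\ell)\in\{0,1\}$ for all $\ell\neq0$. More precisely, exactly one of the following holds.*

1. *$\mathbb P(A_\ell)=0$ for every $\ell$.*
2. *There is a deterministic unit vector $\nu$ such that $|X_t|\to\infty$ and $X_t/|X_t|\to\nu$ almost surely. Moreover, $\mathbb P(A_\ell)=1$ if $\ell\cdot\nu>0$, and $\mathbb P(A_\ell)=0$ if $\ell\cdot\nu\le0$.*

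### Previous results

A nearest-neighbour environment is *elliptic* if all $2d$ transition probabilities are almost surely positive. It is *uniformly elliptic* if they are bounded below by a positive constant. The results below concern nearest-neighbour walks unless stated otherwise.

Solomon [So] treated $d=1$. The zero–one problem goes back to Kalikow [K]. Sznitman and Zerner [SZ] and Zerner [Z1] showed, under ellipticity assumptions, that $X_t/t$ converges to a limit taking at most two values.

Zerner and Merkl [ZM, Z2] proved the zero–one law for elliptic walks in $d=2$. Still in the plane, Holmes and Salisbury [HS1] removed ellipticity, and Slonim [Sl] allowed bounded jumps under a weak irreducibility assumption. For uniformly elliptic walks in $d\ge5$, Berger [B] showed that at most one limiting velocity is nonzero.

Holmes and Salisbury [HS2] recently proved that the velocity is deterministic, in all dimensions and without ellipticity, when the law of $\omega_0$ is supported on two points or on a line segment. They also report two results announced by OpenAI in October 2026. One is a solution of the full problem in the elliptic case. The other is that directional transience implies nonzero velocity under uniform ellipticity.

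Simenhaus [Si] obtained an asymptotic direction for elliptic walks that are transient in an *open set* of directions. Drewitz and Ramírez [DR] refined this. Their classification leaves open, even for $d=2$, the possibility of a walk that is transient in exactly one direction.

### What is new

Granting the announced results, the following are new to our knowledge.

- The law of large numbers and the zero–one law hold in every dimension with no ellipticity and with arbitrary bounded jumps. This settles the problem considered in [HS2] for all i.i.d. environments.
- The law of large numbers holds for dominated jumps. For a non-random environment, this hypothesis is exactly Kolmogorov's necessary and sufficient condition.
- One transient direction gives an asymptotic direction, which excludes the case left open in [DR]. This is new even for elliptic planar walks. It cannot be deduced from nonzero velocity, since elliptic walks can be directionally transient with zero velocity [ST].

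For example, suppose the jumps are bounded and the law of $\omega_0$ is invariant under $z\mapsto-z$. Then $v=0$ and the walk is transient in no direction. This applies to the orthant model of [HS2] at $p=1/2$, in every dimension.

### The hypotheses

*Independence cannot be weakened to finite-range dependence.* Holroyd and Liggett [HL] constructed a stationary 1-dependent proper colouring of $\mathbb Z$ with colours $1,2,3,4$. Let $I$ be the set of its local maxima. Consecutive points of $I$ are at distance between $2$ and $6$. From a point of $I$, jump to the next point of $I$ on the right. From a point of $I^c$, jump to the next point of $I^c$ on the left. This environment is stationary and finitely dependent, with bounded jumps, and both theorems fail for it.

*Domination cannot be weakened to $\mathbb E|X_1|<\infty$.* In $d=1$, take i.i.d. positive integers $m_x$ with finite mean and infinite variance. Put $\omega_x(m_x^2)=1/m_x=1-\omega_x(0)$. Then $\mathbb E|X_1|<\infty$, but $X_t/t\to\infty$.

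### The method

Suppose that a walk $Y$ escapes upwards with positive probability, and that a walk $Z$ never rises above its starting height with positive probability. Run them in separate environments, and translate $Z$ so that it starts at a point of $Y$ at height about $2n$. The two paths then meet, whatever the dimension. Until $Y$ first hits the range of $Z$, separate environments are indistinguishable from a common one. In a common environment, $Y$ could behave like $Z$ from the meeting point on, and so stop rising.

The difficulty is that the starting point of $Z$ depends on the future of $Y$. An entropy bound shows that, for many $n=2^j$, this dependence does not produce an early meeting. A martingale bound shows that for late meetings it costs only a logarithmic factor. Hence the maximal height of $Y$ is of order $2^j$ with probability at least $c/(j\log j)$. These probabilities are not summable, a contradiction. We never force the walk to take a prescribed step, which is why ellipticity is not needed.

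Regeneration times come from [SZ]. The first-moment bound in Lemma 3(d) is essentially due to Zerner; see the discussion in [DR]. The comparison of two opposite walks adapts [ZM, Z2], and starting an opposite walk at the tip of a path is in the spirit of [B]. Lemma 9 extends [Z1].

We have not been able to consult the OpenAI manuscripts, and we use no statement from them. Our recollection, which we could not check, is that their argument in the elliptic case also studies contacts of opposite paths through entropy and the conditional law of an endpoint, after bounding the mean regeneration radius under the assumption that the zero–one law fails. We claim no priority for that strategy. The proofs below use only textbook probability.

## 2. Regeneration

Fix $\ell\ne0$ and call $h(x)=\ell\cdot x$ the *height* of $x$. Write $X[0,t]=(X_0,\dots,X_t)$ and $\mathcal F_t=\sigma(X[0,t])$. This filtration does not contain the environment. A supremum over the empty set is $0$.

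For a finite path $\gamma=(x_0,\dots,x_t)$, let $[\gamma]$ be the set of infinite paths that begin with $\gamma$, and let $\gamma^\circ=\{x_0,\dots,x_{t-1}\}$. Let $\mathcal A$ be either a measurable set of paths that avoid $\gamma^\circ$, or a union of cylinders $[\gamma']$ with each $\gamma'$ avoiding $\gamma^\circ$. Then $P^\omega_{x_0}([\gamma])$ and $P^\omega_y(\mathcal A)$ depend on disjoint sets of sites, so
$$
\int P^\omega_{x_0}([\gamma])\,P^\omega_y(\mathcal A)\,d\mathbb Q=\mathbb P_{x_0}([\gamma])\,\mathbb P_y(\mathcal A).\tag{2.1}
$$

Define the path events
$$
\begin{aligned}
G&=A_\ell\cap\{h(X_t)\ge h(X_0)\text{ for all }t\},\\
G^+&=A_\ell\cap\{h(X_t)>h(X_0)\text{ for all }t\ge1\},\\
B&=\{h(X_t)\le h(X_0)\text{ for all }t\},
\end{aligned}
$$
and put $p=\mathbb P(G)$ and $q=\mathbb P(B)$. When $p>0$, let $\widehat{\mathbb P}=\mathbb P(\cdot\mid G)$.

A time $t\ge1$ is a *record time* if $h(X_t)>h(X_s)$ for all $s<t$. It is a *regeneration time* if, in addition, $(X_{t+s})_{s\ge0}\in G$. Let $\tau_1<\tau_2<\cdots$ be the regeneration times, let $\tau_0=0$, and put $S_k=X_{\tau_k}$. The $k$-th *piece* is the finite path $(X_t-S_{k-1})_{\tau_{k-1}\le t\le\tau_k}$, reindexed to start at time $0$. During this piece the height of $X$ stays in $[h(S_{k-1}),h(S_k)]$.

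**Lemma 3.** *Suppose $\mathbb P(A_\ell)>0$. No assumption is made on the jumps.*

*(a) $p\ge\mathbb P(G^+)>0$.*

*(b) Almost surely, either there are finitely many record times, or $A_\ell$ occurs and there are infinitely many regeneration times. If $\mathbb P(A_\ell)<1$, then $q>0$.*

*(c) Under $\widehat{\mathbb P}$ the pieces are i.i.d. Under $\mathbb P(\cdot\mid A_\ell)$, the path $(X_{\tau_1+t}-S_1)_{t\ge0}$ has the law of $X$ under $\widehat{\mathbb P}$.*

*(d) The number $N_1$ of record times in $(0,\tau_1]$ satisfies $\widehat{\mathbb E}N_1\le1/p$.*

*Proof.* Suppose a path event is invariant under spatial translations and is $\mathbb P$-null. Then for almost every $\omega$ it is $P_x^\omega$-null for all $x$. By the Markov property, almost surely no time shift of $X$ belongs to it.

(a) On $A_\ell$, the path from its last visit to its minimal height belongs to $G^+$. So $G^+$ is not null.

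(b) Let $r_k$ be the $k$-th record time. By the quenched Markov property and (2.1), on $\{r_k<\infty\}$ the conditional probability given $\mathcal F_{r_k}$ that $r_k$ is a regeneration time equals $p$. Thus, for fixed $m$,
$$\mathbb P(\text{some regeneration time is at least }m\mid\mathcal F_t)\ge p$$
at every record time $t\ge m$. Lévy's zero–one law gives the first assertion. If there are finitely many record times, some time shift of $X$ belongs to $B$. This gives the second assertion.

(c) If $\gamma=(x_0,\dots,x_t)$ is a possible value of $X[0,\tau_1]$, then
$$\{X[0,\tau_1]=\gamma\}=[\gamma]\cap\{X_{t+\cdot}\in G\}.$$
By (2.1), for every path event $\mathcal A$,
$$\mathbb P\big(X[0,\tau_1]=\gamma,\ X_{\tau_1+\cdot}-S_1\in\mathcal A\big)=\mathbb P([\gamma])\,p\,\widehat{\mathbb P}(\mathcal A).$$
On this event, $G$ occurs exactly when $\gamma$ has nonnegative heights. Both assertions follow, the first by iteration.

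(d) Again by (2.1),
$$\widehat{\mathbb P}(r_k\text{ is a regeneration time})=\mathbb P\big(r_k<\infty,\ h(X_t)\ge0\text{ for }t\le r_k\big)\ge p.$$
The numbers of record times in successive pieces are i.i.d. The elementary renewal theorem therefore gives $1/\widehat{\mathbb E}N_1\ge p$. ∎

The theorems rest on two propositions, proved in Sections 3 and 4.

**Proposition 4.** *In any i.i.d. environment, if $\mathbb P(A_\ell)>0$ and $\widehat{\mathbb E}|S_1|<\infty$, then $\mathbb P(A_\ell)=1$.*

**Proposition 5.** *If the jumps are bounded and $\mathbb P(A_\ell)>0$, then $\widehat{\mathbb E}\max_{t\le\tau_1}|X_t|<\infty$.*

*Proof of Theorem 2.* Suppose $\mathbb P(A_\ell)>0$ for some $\ell$. The two propositions give $\mathbb P(A_\ell)=1$. Let $\xi=\widehat{\mathbb E}S_1$, which is nonzero because $h(S_1)>0$. By Lemma 3(c), Proposition 5 and the strong law, almost surely
$$\frac{S_k}{k}\to\xi,\qquad \frac1k\max_{\tau_k\le t\le\tau_{k+1}}|X_t-S_k|\to0.$$
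Hence $|X_t|\to\infty$ and $X_t/|X_t|\to\nu:=\xi/|\xi|$. This determines $\mathbb P(A_{\ell'})$ whenever $\ell'\cdot\nu\ne0$.

If $\ell'\cdot\nu=0$, then $\ell'\cdot(S_k-S_1)$ is a random walk with integrable, centred increments. It is recurrent by the Chung–Fuchs theorem, so $\mathbb P(A_{\ell'})=0$. ∎

## 3. Proof of Proposition 4

Assume for a contradiction that $0<\mathbb P(A_\ell)<1$ and $\widehat{\mathbb E}|S_1|<\infty$. Then $p,q>0$. Rescale $\ell$ so that $\widehat{\mathbb E}h(S_1)=1$.

We use two laws for a pair of walks, $Y$ started at $0$ and $Z$ started at $x$.

- Under $\mathbf P_x^{\rm sep}$ they are independent, with annealed laws $\mathbb P_0$ and $\mathbb P_x$.
- Under $\mathbf P_x^{\rm com}$ they are conditionally independent walks in one common environment $\omega\sim\mathbb Q$.

Let
$$\sigma=\inf\{t\ge0:Y_t\in\{Z_s:s\ge0\}\}.$$
If $\gamma$ has $t$ steps and $Y\in[\gamma]$, then $\sigma\ge t$ says exactly that $Z$ avoids $\gamma^\circ$. So (2.1) gives, for every path event $\mathcal A$,
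$$
\mathbf P_x^{\rm sep}(Y\in[\gamma],\ \sigma\ge t,\ Z\in\mathcal A)=\mathbf P_x^{\rm com}(Y\in[\gamma],\ \sigma\ge t,\ Z\in\mathcal A).\tag{3.1}
$$
The same holds with $\sigma=t$ in place of $\sigma\ge t$: add to $\mathcal A$ the requirement that $Z$ visits the endpoint of $\gamma$.

In this section $\tau_k$ and $S_k$ refer to $Y$. Define
$$T_n=\inf\{t:h(Y_t)\ge n/2\},\qquad U_n=\inf\{t:h(Y_t)>3n\},$$
$$V_n=\{x\in\mathbb Z^d:n\le h(x)\le3n\}.$$

### 3.1. A walk from a fixed distant point misses the early part of $Y$

**Lemma 6.** *As $n\to\infty$,*
$$\alpha_n:=\sup_{x\in V_n}\mathbf P_x^{\rm sep}(Y\in G,\ Z\in B,\ \sigma<T_n)\longrightarrow0.$$

*Proof.* Let $G_n=\{T_n<\infty,\ h(Y_t)\ge0\text{ for }t\le T_n\}$. By Lemma 3(b), these events decrease to $\{Y\in G\}$ up to a null set. Summing (3.1) over the values of $Y[0,T_n]$ shows that $G_n\cap\{Z\in B,\ \sigma\ge T_n\}$ has the same probability under the two laws. Hence, uniformly in $x$,
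$$
\begin{aligned}
\mathbf P_x^{\rm sep}(Y\in G,Z\in B,\sigma<T_n)
={}&pq-\mathbf P_x^{\rm com}(Y\in G,Z\in B)\\
&+\mathbf P_x^{\rm com}(Y\in G,Z\in B,\sigma<T_n)+o(1).
\end{aligned}\tag{3.2}
$$
An i.i.d. field is mixing, so as $|x|\to\infty$,
$$\mathbf P_x^{\rm com}(Y\in G,Z\in B)=\int P_0^\omega(G)P_x^\omega(B)\,d\mathbb Q\longrightarrow pq.$$

It remains to bound the last probability in (3.2). Put $g(y)=P_y^\omega(A_\ell)$. If $x\in V_n$ and $\sigma<T_n$, then $Y$ hits the set
$$\{Z_s:\ h(Z_s)-h(Z_0)<-n/2\}.$$
Condition on $\omega$ and $Z$. By the strong Markov property, the probability that $Y$ hits this set and belongs to $A_\ell$ is at most the supremum of $g$ over the set. By translation invariance, the last probability in (3.2) is therefore at most
$$\mathbb E\big[\mathbf 1_B\,\sup\{g(X_s):h(X_s)<-n/2\}\big].$$
By Lévy's zero–one law under $P_0^\omega$, we have $g(X_s)\to\mathbf 1_{A_\ell}$, and this limit is $0$ on $B$. The first time $s$ with $h(X_s)<-n/2$ tends to infinity with $n$. Dominated convergence finishes the proof. ∎

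### 3.2. A walk started on the path of $Y$ meets it late

Let $H_n$ be the Shannon entropy of $S_n$ under $\widehat{\mathbb P}$, with natural logarithms. It is nondecreasing in $n$, since $S_n$ has independent increments. Gibbs' inequality, with reference weights $e^{-|x|/n}$, gives
$$
H_n\le\frac{\widehat{\mathbb E}|S_n|}{n}+\log\sum_{x\in\mathbb Z^d}e^{-|x|/n}\le d\log n+C.\tag{3.3}
$$
Call $j$ *good* if $H_{2^{j+1}}-H_{2^j}\le4d$. For large $N$, the sum of these increments over $N\le j<2N$ is at most $2dN$. Thus, for large $N$,
$$
\text{at least half of the integers in }[N,2N)\text{ are good.}\tag{3.4}
$$

Write $\mathbf P=\mathbf P_0^{\rm sep}$, so that both walks start at $0$, and define
$$\sigma_x=\inf\{t:Y_t\in\{x+Z_s:s\ge0\}\}.$$
The pair $(Y,x+Z)$ has law $\mathbf P_x^{\rm sep}$. We now choose $x=S_{2n}$, and let
$$L_n=\{Y\in G,\ Z\in B,\ S_{2n}\in V_n,\ T_n\le\sigma_{S_{2n}}<U_n\}.$$

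**Lemma 7.** *$\mathbf P(L_{2^j})\to pq$ as $j\to\infty$ through good values.*

*Proof.* Let $n=2^j$ with $j$ good. Condition on $\{Y\in G,Z\in B\}$, which leaves $Y$ and $Z$ independent.

Let $\mu$ be the conditional law of the triple $(Y[0,\tau_n],Z,S_{2n})$. Let $\mu'$ be the law obtained by replacing $S_{2n}$ with an independent copy. The relative entropy $D(\mu\|\mu')$ is the mutual information between $S_{2n}$ and the first two entries. Since $S_{2n}-S_n$ is independent of those entries and is distributed as $S_n$,
$$D(\mu\|\mu')=H_{2n}-H_n\le4d.$$

Let $\mathcal A$ be the set of triples $(\gamma,\zeta,x)$ such that $x\in V_n$ and $\gamma$ hits the range of $x+\zeta$ at a time when it has not yet reached height $n/2$. Then $\mu'(\mathcal A)\le\alpha_n/(pq)\to0$. The standard entropy inequality
$$\mu(\mathcal A)\log\frac1{\mu'(\mathcal A)}\le D(\mu\|\mu')+\log2$$
shows that $\mu(\mathcal A)\to0$.

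By the law of large numbers for $h(S_k)$, with conditional probability tending to $1$ we have $T_n\le\tau_n$ and $S_{2n}\in V_n$. If these hold and the triple is not in $\mathcal A$, then $\sigma_{S_{2n}}\ge T_n$. Also $\sigma_{S_{2n}}\le\tau_{2n}$, because $S_{2n}+Z$ starts at $Y_{\tau_{2n}}$. Finally $\tau_{2n}<U_n$, because $\tau_{2n}$ is a record time at height at most $3n$. ∎

### 3.3. Late meetings make the walk stop rising

Put
$$\varepsilon_n=\mathbb P\Big(n/2\le\sup_{t\ge0}h(X_t)\le3n\Big),$$
and define the increasing function
$$\psi(a)=\int_0^1\min\{1,a/s\}\,ds=a\log(e/a),\qquad 0\le a\le1.$$

**Lemma 8.** *For every $n\ge1$ and $\Lambda>0$,*
$$\mathbf P(L_n)\le\frac{1+H_{2n}}{\Lambda}+\Lambda\,\psi(\varepsilon_n).$$

*Proof.* For $x\in\mathbb Z^d$, consider the annealed martingale
$$w_x(t)=\mathbf P\big(Y\in G,\ S_{2n}=x\ \big|\ Y[0,t]\big)\in[0,1].$$
We regard $w_x(t)$ as a fixed function of the finite path $Y[0,t]$, and use the same function under every law. Define the nondecreasing process
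$$M_t=\sum_x\max_{s\le t}w_x(s).$$
Doob's maximal inequality gives $\mathbf E\sup_t w_x(t)\le\psi(w_x(0))$. Since $w_x(0)=p\,\widehat{\mathbb P}(S_{2n}=x)$, summing over $x$ yields
$$\mathbf EM_\infty\le\psi(p)+pH_{2n}\le1+H_{2n}.$$
By Markov's inequality, it suffices to prove that
$$
\mathbf P(L_n,\ M_\infty\le\Lambda)\le\Lambda\,\psi(\varepsilon_n).\tag{3.5}
$$

Set $\widetilde w_x(t)=w_x(t)\mathbf 1\{M_t\le\Lambda\}$ and $w_x^*=\sup_t\widetilde w_x(t)$. Because $M$ is nondecreasing, every path satisfies
$$
\sum_xw_x^*\le\Lambda.\tag{3.6}
$$
Decompose the event in (3.5) according to $S_{2n}=x$ and $\sigma_x=t$, and weaken $M_\infty\le\Lambda$ to $M_t\le\Lambda$. The event
$$\{Z\in B,\ \sigma_x=t,\ T_n\le t<U_n,\ M_t\le\Lambda\}$$
is determined by $Z$ and $Y[0,t]$. Given these, the event $\{Y\in G,\ S_{2n}=x\}$ has probability $w_x(t)$. Therefore
$$
\begin{aligned}
\mathbf P(L_n,\ M_\infty\le\Lambda)
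&\le\sum_{x\in V_n}\mathbf E_x^{\rm sep}\big[\widetilde w_x(\sigma);\ Z\in B,\ T_n\le\sigma<U_n\big]\\
&=\sum_{x\in V_n}\mathbf E_x^{\rm com}\big[\widetilde w_x(\sigma);\ Z\in B,\ T_n\le\sigma<U_n\big].
\end{aligned}\tag{3.7}
$$
The equality follows from (3.1), since each integrand depends only on $Y[0,\sigma]$ and $Z$.

Now define
$$f(y)=P_y^\omega\big(h(X_t)\le3n\text{ for all }t\big),\qquad F=\sup_{T_n\le t<U_n}f(Y_t).$$
On the event in (3.7), the walk $Z$ hits $\{Y_t:T_n\le t<U_n\}$ and afterwards stays at height at most $3n$. Given $\omega$ and all of $Y$, this has probability at most $F$, by the strong Markov property of $Z$. The law of $(\omega,Y)$ under $\mathbf P_x^{\rm com}$ is $\mathbb P$ for every $x$. Using $\widetilde w_x(\sigma)\le w_x^*$ and (3.6), we bound (3.7) by
$$\sum_x\mathbb E[w_x^*F]\le\Lambda\,\mathbb EF.$$

Finally, fix $s\in(0,1)$. On $\{F>s\}$, stop $Y$ at the first $t\in[T_n,U_n)$ with $f(Y_t)>s$. Its maximal height so far lies in $[n/2,3n]$. With quenched conditional probability greater than $s$, its height never exceeds $3n$ afterwards. Hence $s\,\mathbb P(F>s)\le\varepsilon_n$. Integrating over $s$ gives $\mathbb EF\le\psi(\varepsilon_n)$, which proves (3.5). ∎

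### 3.4. The contradiction

Let $n=2^j$ with $j$ large and good, and take $\Lambda=4(1+H_{2n})/(pq)$. By (3.3), $\Lambda=O(j)$. Lemma 7 gives $\mathbf P(L_n)\ge pq/2$, so Lemma 8 gives
$$\psi(\varepsilon_{2^j})\ge\frac{pq}{4\Lambda}\ge\frac{2c}{j}$$
for a constant $c>0$. Since $\psi$ is increasing and $\psi(c/(j\log j))\sim c/j$, it follows that
$$\varepsilon_{2^j}\ge\frac{c}{j\log j}\qquad\text{for all large good }j.$$
By (3.4), for all large $N$,
$$\sum_{N\le j<2N}\varepsilon_{2^j}\ge\frac{c}{4\log(2N)}.$$
Summing over $N=2^k$ shows that $\sum_j\varepsilon_{2^j}=\infty$.

But a real number lies in at most three of the intervals $[2^{j-1},3\cdot2^j]$. Hence $\sum_j\varepsilon_{2^j}\le3$. This contradiction proves Proposition 4. ∎

## 4. Proof of Proposition 5

Suppose the radius of a piece had infinite mean. We will tilt the height function slightly, so that a positive fraction of the progress in the tilted direction is made during long, almost horizontal stretches. But at each record of the tilted height the walk has a fixed chance to climb away through unvisited sites, and this makes such stretches too rare.

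Let $\rho$ bound the jump lengths, and rescale $\ell$ so that $|\ell|=1/\rho$. Let $\theta$ range over the $2d$ linear functionals $x\mapsto\pm x_i/\rho$. One step changes $h$, and each $\theta$, by at most $1$. For $k\ge1$ put
$$W_k=h(S_k-S_{k-1}),\qquad R_k^\theta=\max_{\tau_{k-1}\le t\le\tau_k}\theta(X_t-S_{k-1}),\qquad R_k=\max_\theta R_k^\theta.$$
Then $R_1>0$ and $0<W_1\le N_1$. In particular, $\widehat{\mathbb E}W_1<\infty$ by Lemma 3(d). Assume for a contradiction that $\widehat{\mathbb E}R_1=\infty$.

### Step 1. Choosing the tilt

We have $\widehat{\mathbb P}(G^+)>0$, and $h(S_k)/k$ converges to a positive finite limit. Hence there are $c\in(0,1/2)$ and $\beta>0$ such that, with $\widehat{\mathbb P}$-probability at least $2\beta$,
$$
2ck\le h(X_t)\le k/c\qquad\text{for all }k\ge1\text{ and }\tau_{k-1}<t\le\tau_k.\tag{4.1}
$$
The constants $c$ and $\beta$ are fixed from now on.

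For each integer $n\ge1$, choose $\eta=\eta_n>0$, by continuity, so that
$$\widehat{\mathbb E}\min\{\eta R_1,n\}=\beta c.$$
Since $\widehat{\mathbb E}R_1=\infty$, we have $\eta_n\to0$. We consider only $n$ with $\eta\le1$.

By the maximal ergodic inequality, with $\widehat{\mathbb P}$-probability at least $1-\beta$ we have $\sum_{i\le k}\min\{\eta R_i,n\}\le ck$ for all $k$. On this event none of the first $n$ terms is truncated, because $cn<n$. Thus, with $\widehat{\mathbb P}$-probability at least $\beta$, both (4.1) and
$$
\eta(R_1+\dots+R_k)\le ck\qquad\text{for all }k\le n\tag{4.2}
$$
hold.

Since $R_1=\max_\theta R_1^\theta$, we can choose $\theta=\theta_n$ such that the variables $Q_k=\min\{\eta R_k^\theta,cn\}$ satisfy
$$
\widehat{\mathbb E}Q_1\ge\frac{\beta c^2}{2d}.\tag{4.3}
$$
Define the tilted height and a wedge by
$$u=h+\eta\theta,\qquad\mathcal C=\{x:0\le u(x)\le2h(x)\}.$$
One step changes $u$ by at most $2$. When (4.1) and (4.2) hold, $|\eta\theta(X_t)|\le h(X_t)/2$ for all $t\le\tau_n$, and $u(S_n)\ge cn$. Consequently
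$$
\mathbb P\big(X\text{ stays in }\mathcal C\text{ up to and including a time at which }u\ge cn\big)\ge\beta p.\tag{4.4}
$$

### Step 2. Flat stretches are unlikely

Call $t\ge1$ a *$u$-record* if $u(X_t)>u(X_s)$ for all $s<t$. For real $y>0$, let $T(y)=\inf\{t:u(X_t)\ge y\}$. When finite, this is a $u$-record.

Fix an integer $K\ge1$. Call the level $y$ *flat* if $T=T(y)$ is finite and there is $t>T$ such that
$$
K(2a+2)<\min\{u(X_t)-u(X_T),\ cn\},\quad\text{where } a=\max_{T\le r,s\le t}|h(X_r)-h(X_s)|.\tag{4.5}
$$
We claim that for every $y>0$,
$$
\mathbb P(y\text{ is flat})\le(1-\beta p)^K.\tag{4.6}
$$

To prove this, define a sequence of trials. Put $s_1=T(y)$. Given $s_i<\infty$, let $s_i'$ be the first time after $s_i$ at which the walk is outside $X_{s_i}+\mathcal C$. Let $s_{i+1}$ be the first $u$-record at or after $s_i'$. Trial $i$ *succeeds* if $u(X_s)-u(X_{s_i})\ge cn$ for some $s\in[s_i,s_i')$.

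The wedge $X_{s_i}+\mathcal C$ contains no site visited before $s_i$. By (2.1) and (4.4), on $\{s_i<\infty\}$ trial $i$ succeeds with conditional probability at least $\beta p$ given $\mathcal F_{s_i}$. If $s_{i+1}<\infty$, the outcome is known by time $s_{i+1}$. Hence
$$
\mathbb P(s_{K+1}<\infty\text{ and the first }K\text{ trials fail})\le(1-\beta p)^K.\tag{4.7}
$$

Now suppose that (4.5) holds. Replace $t$ by the first time at which $u(X_\cdot)$ attains its maximum on $[T,t]$. This preserves (4.5), so we may assume that $t$ is a $u$-record. We show by induction that, for $1\le i\le K+1$,
$$
s_i\le t\qquad\text{and}\qquad u(X_{s_i})-u(X_T)\le(i-1)(2a+2).\tag{4.8}
$$
The case $i=1$ is clear. Suppose (4.8) holds for some $i\le K$. By the definitions of $\mathcal C$ and $a$,
$$u(X_s)-u(X_{s_i})\le2a\qquad\text{whenever }s_i\le s<s_i'\text{ and }s\le t.$$
If $s_i'>t$, taking $s=t$ contradicts (4.5). So $s_i'\le t$, and trial $i$ fails because $2a<cn$. Since $t$ is a $u$-record, $s_{i+1}\le t$. Before time $s_{i+1}$ the maximum of $u$ is at most $u(X_{s_i})+2a$, so $u(X_{s_{i+1}})\le u(X_{s_i})+2a+2$.

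This completes the induction and shows that the event in (4.7) occurs. So (4.6) holds.

Let $\mathcal L$ be the Lebesgue measure of the set of flat levels in $(0,2n/c]$. By (4.6) and Fubini's theorem,
$$
\widehat{\mathbb E}\mathcal L\le\frac{2n}{cp}(1-\beta p)^K.\tag{4.9}
$$

### Step 3. Wide pieces produce many flat levels

For $1\le i\le n$, let $D_i$ be the event that, for all $1\le k\le i-1$,
$$2ck\le W_{i-1}+\dots+W_{i-k}\le k/c,\qquad\eta(R_{i-1}+\dots+R_{i-k})\le ck.$$
This event is independent of the $i$-th piece. Reversing the order of the first $i-1$ pieces and using (4.1) and (4.2), we get $\widehat{\mathbb P}(D_i)\ge\beta$.

Suppose $D_i$ occurs. If time $t$ lies in piece $i-k$, where $1\le k\le i-1$, then
$$
u(X_t)-u(S_{i-1})\le-\sum_{m=1}^{k-1}W_{i-m}+2\eta\sum_{m=1}^{k}R_{i-m}\le-2c(k-1)+2ck\le1.
$$
It follows that
$$
0\le\max_{t\le\tau_{i-1}}u(X_t)\le u(S_{i-1})+1,\qquad u(S_{i-1})\le n/c+cn.\tag{4.10}
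$$

During piece $i$ the height stays in $[h(S_{i-1}),h(S_{i-1})+W_i]$. In particular, $u$ reaches at least $u(S_{i-1})+Q_i$ during this piece. Consider any level $y$ with
$$
u(S_{i-1})+1<y<u(S_{i-1})+Q_i-2-K(2W_i+2).\tag{4.11}
$$
By (4.10), we have $0<y\le2n/c$ and $T(y)\in(\tau_{i-1},\tau_i]$. Since $u(X_{T(y)})\le y+2$, the value of $u$ rises by more than $K(2W_i+2)$ after time $T(y)$ and within the same piece. Moreover, (4.11) forces $K(2W_i+2)<Q_i\le cn$. So $y$ is flat.

The intervals (4.11) obtained for different $i$ are disjoint, because the corresponding times $T(y)$ lie in different pieces. Using (4.3), we obtain
$$
\begin{aligned}
\widehat{\mathbb E}\mathcal L&\ge n\beta\,\widehat{\mathbb E}\big(Q_1-3-K(2W_1+2)\big)^+\\
&\ge n\beta\Big(\frac{\beta c^2}{2d}-\widehat{\mathbb E}\min\{\eta R_1,\ 3+K(2W_1+2)\}\Big).
\end{aligned}
$$
Let $n\to\infty$ with $K$ fixed. The last expectation tends to $0$ by dominated convergence, because $\eta_n\to0$ and $\widehat{\mathbb E}W_1<\infty$. Comparing with (4.9) gives
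$$\frac{\beta^2c^2}{2d}\le\frac{2}{cp}(1-\beta p)^K.$$
This is false for large $K$, and Proposition 5 follows. ∎

## 5. Proof of Theorem 1

Assume the jumps are dominated, and write $\Delta_t=X_t-X_{t-1}$. Generate each jump length from a fresh uniform variable by the quantile transform. This couples the walk with i.i.d. copies $J_t$ of $J$ so that $|\Delta_t|\le J_t$. Hence, almost surely, for every integer $r\ge0$,
$$
\limsup_{t\to\infty}\frac1t\sum_{s\le t}|\Delta_s|\,\mathbf 1\{|\Delta_s|>r\}\le E[J;\,J>r].\tag{5.1}
$$
In this section $\ell$ is one of $\pm e_1,\dots,\pm e_d$, so heights are integers.

**Lemma 9.** *If $\mathbb P(A_\ell)=0$, then the set of record times has density zero almost surely.*

*Proof.* For integers $b,k\ge1$, let
$$\pi(b,k)=\mathbb P\big(h(X_s)\ge s/b\text{ for }0\le s\le k\big).$$
Since $\mathbb P(A_\ell)=0$, we have $\pi(b,k)\to0$ as $k\to\infty$.

Take also an integer $a\ge0$ and a site $z$ with $h(z)\ge0$. Let $\mathcal E_t(a,z,b,k)$ be the event that $t$ is a record time, that $X_{t+a}=X_t+z$, and that
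$$h(X_{t+a+s}-X_{t+a})\ge s/b\qquad\text{for }0\le s\le k.$$
Given $X[0,t]$, with $t$ a record time, the quenched probability of this event is at most the quenched probability that a walk started at $X_t+z$ satisfies the displayed inequalities. Those $k$ steps avoid all sites visited before $t$. So (2.1) gives
$$\mathbb P\big(\mathcal E_t(a,z,b,k)\mid\mathcal F_t\big)\le\pi(b,k).$$
The event belongs to $\mathcal F_{t+a+k}$. Apply the strong law for bounded martingale differences along each residue class modulo $a+k$. Almost surely, for all choices of the parameters,
$$
\limsup_{n\to\infty}\frac1n\sum_{t=1}^n\mathbf 1_{\mathcal E_t(a,z,b,k)}\le\pi(b,k).\tag{5.2}
$$

Fix a path that satisfies (5.1) and (5.2), and suppose its record times have positive upper density. Put
$$\kappa_t=\max_{s\le t}h(X_s)-\max_{s\le t-1}h(X_s).$$
Then $0\le\kappa_t\le|\Delta_t|$, and $\kappa_t>0$ exactly at record times. Consider the empirical measures
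$$\frac1n\sum_{t=1}^n\delta_{(\Delta_{t+s},\,\kappa_{t+s})_{s\ge0}}$$
on sequences in $\mathbb Z^d\times\mathbb Z$. They are tight by (5.1). Along a suitable subsequence they converge to a shift-invariant law $\mu$ with $\mu(\kappa_0>0)>0$ and $\int|\Delta_0|\,d\mu<\infty$. The alphabet is discrete, so the probabilities of all events depending on finitely many coordinates converge.

Write $x_s=\Delta_1+\dots+\Delta_s$. Under $\mu$, as along the original path,
$$h(x_s)=\kappa_1+\dots+\kappa_s\qquad\text{whenever }\kappa_0>0\text{ and }\kappa_s>0.$$
By Birkhoff's theorem, $h(x_s)/s$ and $(\kappa_1+\dots+\kappa_s)/s$ both converge $\mu$-almost surely. The second limit is the conditional expectation of $\kappa_0$ given the invariant $\sigma$-field, so it is positive almost surely on $\{\kappa_0>0\}$. On that event $\kappa_s>0$ infinitely often, and the two limits agree.

Thus, almost surely on $\{\kappa_0>0\}$, there is $b$ with $h(x_s)-s/b\to\infty$. Choose $s_0$ with $h(x_s)\ge0$ for $s\ge s_0$, and let $a$ minimise $h(x_s)-s/b$ over $s\ge s_0$. Then $h(x_a)\ge0$ and $h(x_{a+s}-x_a)\ge s/b$ for all $s\ge0$.

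By countability, there are fixed $a$, $b$ and $z$ with $h(z)\ge0$ such that
$$\mu\big(\kappa_0>0,\ x_a=z,\ h(x_{a+s}-x_a)\ge s/b\text{ for all }s\ge0\big)>0.$$
By (5.2), this probability is at most $\pi(b,k)$ for every $k$. This is a contradiction. ∎

*Proof of Theorem 1.* There are two cases.

**Case 1: some $\ell\in\{\pm e_1,\dots,\pm e_d\}$ has $\mathbb P(A_\ell)>0$ and $\widehat{\mathbb E}\tau_1<\infty$.** By (5.1) with $r=0$, we have $\widehat{\mathbb P}$-almost surely
$$\limsup_{k\to\infty}\frac1k\sum_{s\le\tau_k}|\Delta_s|\le E[J]\,\widehat{\mathbb E}\tau_1.$$
By the strong law for nonnegative variables, the total length $\sum_{s\le\tau_1}|\Delta_s|$ of a piece therefore has finite mean. In particular $\widehat{\mathbb E}|S_1|<\infty$, and Proposition 4 gives $\mathbb P(A_\ell)=1$.

By Lemma 3(c), $\mathbb P$-almost surely $S_k/k\to\widehat{\mathbb E}S_1$ and $\tau_k/k\to\widehat{\mathbb E}\tau_1$, and the total length of the $k$-th piece is $o(k)$. Hence
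$$\frac{X_t}{t}\longrightarrow\frac{\widehat{\mathbb E}S_1}{\widehat{\mathbb E}\tau_1}\qquad\mathbb P\text{-almost surely}.$$

**Case 2: there is no such $\ell$.** We claim that for each $\ell=\pm e_i$ the record times have density zero almost surely. If $\mathbb P(A_\ell)=0$, this is Lemma 9. Otherwise $\widehat{\mathbb E}\tau_1=\infty$, and we use Lemma 3. Off $A_\ell$ there are finitely many record times. On $A_\ell$ there are $O(k)$ record times up to $\tau_{k+1}$, while $\tau_k/k\to\infty$. This proves the claim.

For every integer $r\ge0$,
$$\max_{s\le t}h(X_s)\le r\cdot\#\{\text{record times}\le t\}+\sum_{s\le t}|\Delta_s|\,\mathbf 1\{|\Delta_s|>r\}.$$
Divide by $t$, use the claim and (5.1), and let $r\to\infty$. We get $\limsup_t\ell\cdot X_t/t\le0$ for each of the $2d$ directions $\ell$. Hence $X_t/t\to0$ almost surely. ∎
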